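# On real components of surfaces near the Bogomolov–Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a real surface of general type with $H_1(X(\mathbf C);\mathbf Z/2)=0$. We prove that, as $c_1^2/c_2\to3$, only $o(c_2)$ components of $X(\mathbf R)$ are spheres, projective planes, tori or Klein bottles. Hence $X(\mathbf R)$ has at most $(\frac15+o(1))c_2$ components, whereas the inequalities of Smith and Comessatti allow $\frac13c_2$. The proof shows that the Kähler–Einstein metric is negatively curved outside a submanifold whose total Betti number is $o(c_2)$.

## §0. Introduction

Let $X$ be a smooth, geometrically irreducible projective surface over $\mathbf R$, and let $\sigma$ be the conjugation of $X(\mathbf C)$. Denote by $s$ the number of components of $X(\mathbf R)$. It is the rank of the Witt group of $X$ [Ma], and evaluation at real points defines a map [CT-P]
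$$ {}_2Br(X)\to(\mathbf Z/2)^s. \tag{0–1}$$
For Enriques surfaces, Nikulin and Sujatha [NS] related ${}_2Br(X)$ to the real components and deduced that $s\le6$. Behind this lies Harnack's problem: how large can $s$ be, given the complex invariants?

The general answer rests on two classical inequalities (see [DK]). Write $b_*$ for the total Betti number mod 2, and suppose for the moment that $H_1(X(\mathbf C);\mathbf Z/2)=0$. Smith's inequality is $b_*(X(\mathbf R))\le c_2$. Comessatti's is $\chi(X(\mathbf R))\le h^{1,1}=(5c_2-c_1^2)/6$. Their sum gives
$$ s\le\frac{11c_2-c_1^2}{24}. \tag{0–2}$$
Brugallé [Br] proved that (0–2) is asymptotically sharp for double planes. We know of no earlier improvement of its leading term for simply connected surfaces, in any range of the slope $c_1^2/c_2$.

We obtain such an improvement for slopes close to the maximal value 3. These slopes occur [So], even for simply connected surfaces [RU].

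**Definition 0.1.** Let $s_{sph}$ be the number of components of $X(\mathbf R)$ homeomorphic to $S^2$, and $s_+$ the number of components with $\chi\ge0$. Put $\beta=\dim H_1(X(\mathbf C);\mathbf Z/2)$. If the Albanese image of $X_{\mathbf C}$ is a curve, let $\gamma$ be its genus; otherwise put $\gamma=0$.

**Theorem 0.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that every real surface of general type with $c_1^2\ge(3-\delta)c_2$ satisfies*
$$ s_{sph}\le\varepsilon c_2+4\gamma,\qquad s_+\le\varepsilon c_2+4\beta. $$

*Proof.* See Sect. 3.4.

The right side of (0–2) is at least $c_2/3$, and so is Comessatti's bound. For $\beta=0$, the next theorem lowers both by a fixed multiple of $c_2$.

**Theorem 0.2.** *For every $\varepsilon>0$ there is $\delta>0$ such that every real surface of general type with $c_1^2\ge(3-\delta)c_2$ satisfies*
$$ s\le\Big(\frac15+\varepsilon\Big)c_2+4\beta,\qquad \chi(X(\mathbf R))\le\varepsilon c_2+8\beta. $$
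*If $X(\mathbf R)$ is orientable, $\frac15$ can be replaced by $\frac16$.*

**Corollary 0.3.** *Suppose in addition that $\beta=0$ and $s>0$, and let $\rho_+$ be the rank of $\operatorname{Pic}X$. Then the kernel of (0–1) has dimension at least $s-1+(\frac12-\varepsilon)c_2-\rho_+$.*

*Proof.* For both statements, see Sect. 3.5.

These results follow from a decomposition of the complex surface.

**Theorem 0.4.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $X$ be a minimal complex surface of general type with $c_1^2\ge(3-\delta)c_2$. Then there is a compact 4-dimensional submanifold $U\subset X$, possibly empty, with all $(-2)$-curves in its interior, such that:*

*(a) the Kähler–Einstein metric has negative sectional curvature on $X\setminus U$;*

*(b) $|\chi(U)|\le\varepsilon c_2$;*

*(c) $\partial U$ has at most $\varepsilon c_2$ components, and their fundamental groups can be generated by at most $\varepsilon c_2$ elements in total.*

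*If $X$ is real, $U$ can be chosen $\sigma$-invariant.*

*Proof.* See Sect. 3.3.

Two earlier results are close to Theorem 0.1. If $c_1^2=3c_2$, then $X$ is a ball quotient [Y] and its real components are totally geodesic, so $s_+=0$. Kharlamov and Kulikov [KK] used this to study real Miyaoka–Yau surfaces. If the spherical components can be contracted to nodes in a degeneration, Miyaoka's bound [Mi] gives $s_{sph}\le\frac29(3c_2-c_1^2)$. We assume neither a uniformization nor a degeneration.

The defect $3c_2-c_1^2$ measures, in $L^2$, how far the metric is from being complex hyperbolic. Together with the estimates of Cheeger and Tian [ChT], it controls most of the *volume* of $X$; we record this in §1. That alone does not bound the number of real components, because a collapsed region of tiny volume could carry a great deal of topology. The main work is to separate that region from the rest by a topologically simple hypersurface.

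For this we pass to a limit at a random base point, as in [A+] and [AB]. In §2 we show that the limit has no cusps of finite volume, using the Hodge index theorem and Noether's congruence. In §3 mass transport then produces the hypersurface, and Smith theory and generic vanishing finish the proof.

## §1. The Kähler–Einstein metric and its limits

Let $X$ be a minimal complex surface of general type, $\bar X$ its canonical model, and $\Sigma$ the set of singular points of $\bar X$. There is a unique orbifold Kähler metric $g$ on $\bar X$ with $\mathrm{Ric}=-\frac32g$ ([Y], [Ko]). By uniqueness, every real structure is an isometry. Let $\omega$ be the Kähler form and $V$ the volume.

Let $\mathbf H$ be the complex hyperbolic plane, with sectional curvatures in $[-1,-\frac14]$. The curvature tensor $Rm$ of $g$ is that of $\mathbf H$ plus the anti-self-dual Weyl tensor $W^-$. Fix an absolute constant $\eta>0$ such that $|W^-|\le\eta$ implies negative sectional curvature.

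**Definition 1.1.** The *defect measure* on $\bar X$ is
$$ \nu=\frac{|W^-|^2}{8\pi^2}\,d\mathrm{vol}+\sum_{p\in\Sigma}\Big(\chi(E_p)-\frac1{|G_p|}\Big)\delta_p, $$
where $E_p\subset X$ is the exceptional set and $G_p$ the local group. Each atom has mass at least $3/2$.

We identify a domain $U\subset\bar X$ whose boundary misses $\Sigma$ with its preimage in $X$. Its topological invariants always refer to the preimage. The Gauss–Bonnet formula reads
$$ \chi(U)=\frac{3\,\mathrm{vol}\,U}{8\pi^2}+\nu(U)+\int_{\partial U}\Theta, \tag{1–1}$$
where $|\Theta|$ is bounded in terms of $|Rm|$ and the second fundamental form. Since $c_1(K)=[3\omega/4\pi]$, we get
$$ c_1^2=\frac{9V}{8\pi^2},\qquad 3c_2-c_1^2=3\nu(\bar X). \tag{1–2}$$

Below, $C$ and $c$ denote positive absolute constants, and $T_r(E)$ is the $r$-neighbourhood of $E$. Put $v(x)=\mathrm{vol}\,B(x,1)$. By the Bishop–Gromov inequality, which also holds for orbifolds, there is an absolute constant $A>1$ such that
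$$ v(y)\le Av(x)\quad\text{if } d(x,y)\le10. \tag{1–3}$$
Bishop's inequality and Fubini's theorem give
$$ \mathrm{vol}\{x:\nu(B(x,R))\ge a\}\le C(R)\,\nu(\bar X)/a. \tag{1–4}$$

We use two estimates for Einstein 4-manifolds with Einstein constant in $[-3,3]$ [ChT, Theorems 0.8 and 1.26]. There is an absolute constant $e_0>0$ such that:

**(E1)** If $r\le1$ and $\int_{B(x,r)}|Rm|^2\le e_0$, then $|Rm|\le Cr^{-2}$ on $B(x,r/2)$.

**(E2)** Let $E$ be a bounded open set. If $v(x)\le e_0$ and $\int_{B(x,1)}|Rm|^2\le e_0$ for all $x\in T_1(E)$, then $\int_E|Rm|^2\le C\,\mathrm{vol}(T_1(E)\setminus E)$.

Their proofs are local, and we apply them only at a definite distance from $\Sigma$.

For the rest of §1, in Theorem 2.3 and in Sect. 3.2, $X_k$ is a sequence of minimal surfaces of general type with $c_1^2/c_2\to3$. By (1–2),
$$ \nu_k(\bar X_k)=o(V_k). \tag{1–5}$$
A *complex hyperbolic surface* will mean $\Gamma\backslash\mathbf H$, with $\Gamma\subset PU(2,1)$ discrete and torsion free.

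**Lemma 1.1.** *Let $x_k\in\bar X_k$. Suppose that $\inf v(x_k)>0$ and that $\nu_k(B(x_k,R))\to0$ for each $R$. Then a subsequence of $(\bar X_k,x_k)$ converges smoothly, together with the complex structures, to a pointed complex hyperbolic surface.*

*Proof.* Each ball $B(x_k,R)$ eventually misses $\Sigma$. On balls of radius $r\le 1$ inside it, $\int|Rm|^2\le Cr^4+o(1)$. So (E1) bounds the curvature, and the lower volume bound then bounds the injectivity radius from below. The compactness theorem for Einstein metrics gives a complete smooth Kähler limit. In the limit $W^-=0$. ∎

**Lemma 1.2.** *The function $\varphi(t)=\limsup_k\mathrm{vol}\{v<t\}/V_k$ tends to $0$ as $t\to0$.*

*Proof.* Fix a small absolute constant $e_1>0$. For small $t$ put
$$E=\{x: v(x)<t,\ \nu(\bar B(x,3))<e_1\}.$$
This set is open. For $x\in T_1(E)$ we have $v(x)\le At$ and $\int_{B(x,1)}|Rm|^2\le C(e_1+At)$, so (E2) applies. Since $|Rm|\ge c$, it gives $\mathrm{vol}\,E\le C\,\mathrm{vol}(T_1(E)\setminus E)$.

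A point of $T_1(E)\setminus E$ satisfies $t\le v(x)\le At$ or $\nu(\bar B(x,3))\ge e_1$. By (1–4) and (1–5), it follows that $\varphi(t)\le\frac C{C+1}\varphi(2At)$ for all small $t$. Iterating proves the lemma. ∎

Let $\mathcal M$ be the space of pointed complete Riemannian 4-manifolds with the topology of smooth convergence. A measure $\mu$ on $\mathcal M$ is *unimodular* if every Borel function $F\ge0$ of doubly pointed manifolds satisfies the mass transport identity
$$ \int\!\!\int_M F(M,x,y)\,dy\,d\mu(M,x)=\int\!\!\int_M F(M,x,y)\,dx\,d\mu(M,y). \tag{1–6}$$
We need three facts from [AB]. The space $\mathcal M$ is Polish. A closed manifold with a uniformly distributed base point defines a unimodular probability measure. Weak limits of unimodular probability measures are unimodular.

Choose a smooth metric $\hat g_k$ on $X_k$ which differs from $g_k$ only over a small subset of $T_1(\Sigma)$, of volume $o(V_k)$ in both metrics. Take it $\sigma$-invariant if $X_k$ is real. Let $\mu_k$ be the resulting measure on $\mathcal M$.

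**Proposition 1.3.** *A subsequence of $\mu_k$ converges weakly to a unimodular probability measure $\mu$ concentrated on complex hyperbolic surfaces.*

*Proof.* Put
$$G_k(t)=\{x:v(x)\ge t,\ \nu_k(B(x,R_k))\le1/R_k\}.$$
If $R_k\to\infty$ slowly enough, (1–4) shows that the complement of $G_k(t)$ has volume at most $(\varphi(t)+o(1))V_k$. By Lemma 1.1, $\bigcup_kG_k(t)$ is relatively compact in $\mathcal M$, and all its limit points as $k\to\infty$ are complex hyperbolic. By Lemma 1.2 the sequence $\mu_k$ is therefore tight, and Prokhorov's theorem applies. ∎

We pass to this subsequence.

## §2. The limit has no cusps of full rank

A complex hyperbolic surface $\Gamma\backslash\mathbf H$ has a *cusp of full rank* if a maximal parabolic subgroup $\Gamma_0\subset\Gamma$ acts cocompactly on its horospheres. The quotient of a sufficiently deep horoball by $\Gamma_0$ then embeds in the surface. We first recall its geometry.

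Write $\mathbf H=\{(z,\zeta):\mathrm{Im}\,\zeta>|z|^2\}$, with the fixed point at infinity. Let $h$ be a Busemann function which decreases into the cusp. Horoballs are strictly pseudoconvex, and the area of the cross-section $\{h=a\}$ is proportional to $e^{2a}$.

By [Au], the Heisenberg translations in $\Gamma_0$ form a lattice of finite index. The quotient is a group of rotations in $z$ whose order divides 12. Put $\Omega=dz\wedge d\zeta$. Then $(\Omega/|\Omega|)^{\otimes12}$ descends to a unit section of $K^{\otimes12}$ on the cusp, with covariant derivative bounded by an absolute constant. There are two cases.

*Case 1.* The rotation group is nontrivial. Then the cross-section has $b_1=0$.

*Case 2.* The rotation group is trivial. Then the cusp is a punctured disc bundle in a line bundle $\mathcal L$ of degree $-n<0$ over an elliptic curve. In a fibre coordinate $w$, the form $\Omega$ is a constant multiple of $dz\wedge dw/w$.

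We shall show that closing up such a cusp inside $\bar X$ requires a definite amount of defect.

**Lemma 2.1.** *Let $a_1,a_2$ be closed real 2-forms on $\bar X$ with disjoint supports. Suppose that $|a_i|\le C_0$, and that outside a set of volume $\tau$ each $a_i$ is pointwise equal to $\omega$ or to $0$. Then*
$$\min_i\mathrm{vol}\{a_i=\omega\}\le C_1\tau,$$
*where $C_1$ depends only on $C_0$.*

*Proof.* Let $b_i$ be the orthogonal projection of $a_i$ to the harmonic forms of type $(2,0)+(0,2)$. Since $\omega$ is pointwise orthogonal to forms of these types, $\|b_i\|^2\le C_0^2\tau$. The classes $e_i=[a_i]-[b_i]$ have type $(1,1)$, and
$$ e_i^2\ge2\,\mathrm{vol}\{a_i=\omega\}-O(\tau),\qquad |e_1\cdot e_2|=|[b_1]\cdot[b_2]|\le C_0^2\tau. $$
If both squares are positive, the Hodge index theorem gives $e_1^2e_2^2\le(e_1\cdot e_2)^2$. In every case, then, $\min e_i^2\le C_0^2\tau$. ∎

**Lemma 2.2.** *There are absolute constants $D>3$ and $\tau_0>0$ with the following property. Let $Q=\{a\le h\le a+D\}$ be a collar in a cusp of full rank, with*
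$$\tau=\mathrm{vol}\{a\le h\le a+3\}\le\tau_0.$$
*Suppose that $Q$ is embedded in $\bar X\setminus\Sigma$ so that the two metrics and the two complex structures are sufficiently $C^3$-close; the required closeness may depend on $Q$.*

*Then $P=\{h=a+\frac32\}$ bounds a connected domain $W\subset\bar X$, on the side of smaller $h$, such that*
$$ \mathrm{vol}\,W<\mathrm{vol}\,Q,\qquad\nu(W)\ge\tfrac12. $$

*Proof.* **Step 1: the inner side is small.** Transfer the unit section of $K^{\otimes12}$ to $\bar X$. Its connection form gives $\omega=d\alpha$ on $Q$, with $|\alpha|\le C$. We can therefore cut off $\omega$ across either of the layers $\{a\le h\le a+1\}$ and $\{a+2\le h\le a+3\}$, keeping it closed and bounded. To do so, replace it there by $d(\psi(h)\alpha)$, where $\psi$ is a fixed cutoff function vanishing on the side of $P$.

Suppose that $P$ separates $\bar X$. The two cutoffs give forms $a_1,a_2$ supported on the two sides of $P$. By Lemma 2.1, one side has volume at most $C\tau$. The outer side contains $\{a+3\le h\le a+D\}$, whose volume is at least $ce^{2D}\tau$ for large $D$. Fix $D$ large enough. Then the small side is the inner one, which we call $W$, and
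$$ \mathrm{vol}\,W\le C\tau<\mathrm{vol}\,Q. \tag{2–1}$$

If $P$ did not separate, we could pass to the connected double cover dual to $P$. The two lifts of $P$ divide it into two halves, each of volume at least $ce^{2D}\tau$. The same cutoffs would then contradict Lemma 2.1 on the cover.

**Step 2: the topology of $W$.** Assume that $\nu(W)<\frac12$. By (1–1) and (2–1), $|\chi(W)|<\frac12+C\tau$. For small $\tau_0$ this forces
$$ \chi(W)=0. \tag{2–2}$$

The boundary of $W$ is strictly pseudoconvex. So its interior becomes a two-dimensional Stein space after finitely many curves are contracted [Gra]. Such a space has $H_3=0$ [Na], and hence $H_3(W;\mathbf Q)=0$. By duality, $H_1(P;\mathbf Q)\to H_1(W;\mathbf Q)$ is surjective.

In Case 1 we get $\chi(W)=1+b_2(W)>0$, which contradicts (2–2).

**Step 3: Noether's congruence.** In Case 2, the transferred form $\Omega$ trivializes $K$ along $P$. It defines a relative Chern class $\kappa\in H^2(W,P;\mathbf Z)$, represented by $3a_1/4\pi$, where $a_1$ is the cut-off form supported in $W$. By (2–1), $|\kappa^2|\le C\tau$. For small $\tau_0$ this gives $\kappa^2=0$.

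Glue to $W$ the disc bundle $\{|w|\ge\mathrm{const}\}\subset\mathbf P(\mathcal L\oplus\mathcal O)$. Its core is an elliptic curve $E$ with $E^2=n$. Interpolating between the two nearby complex structures along $P$, we obtain a closed almost complex manifold $\hat W$. The form $\Omega$ extends over the disc bundle without zeros and with a simple pole along $E$. Therefore
$$ c_1^2(\hat W)=\kappa^2+E^2=n,\qquad c_2(\hat W)=\chi(W)+\chi(E)=0. $$

Noether's congruence $c_1^2+c_2\equiv0\pmod{12}$ holds for closed almost complex 4-manifolds. Hence $n\ge12$, and the signature of $\hat W$ is $n/3\ge4$. On the other hand, Step 2 gives $b_1(\hat W)\le b_1(E)=2$, so
$$b_2(\hat W)=2b_1(\hat W)-2\le2.$$
This is a contradiction. ∎

Step 3 is modelled on the numerical study of smoothings and fillings of simple elliptic singularities [LW], [OO].

**Theorem 2.3.** *Almost every surface with respect to $\mu$ has no cusp of full rank.*

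*Proof.* Suppose the contrary. Then, for some $R$, the pointed surfaces $(M,x)$ for which $B(x,R)$ contains a collar $Q$ as in Lemma 2.2 form a set of positive outer measure.

For each such $(M,x)$, choose a small open neighbourhood in $\mathcal M$. If $(X_k,y)$ lies in it and $d(y,\Sigma)>R+3$, then $B(y,R+1)$ contains a copy of $Q$ to which Lemma 2.2 applies. Here closeness of the Kähler metrics implies closeness of the complex structures up to sign, since $\mathbf H$ has holonomy $U(2)$; the sign is immaterial.

The union of these neighbourhoods is open and has positive measure. By weak convergence and (1–4), there is $p>0$ such that these points $y$ fill a volume at least $pV_k$ for large $k$. A maximal $(2R+2)$-separated family $y_1,\dots,y_l$ of them has $l\ge pV_k/C(R)$. Lemma 2.2 gives domains $W_1,\dots,W_l$.

We claim that for $i\ne j$ the domains $W_i$ and $W_j$ are disjoint. All sufficiently small values of $\tau$ occur in every cusp. So, after enlarging $R$, we may assume from the start that all the collars have the same $\tau$, and hence the same volume in the model. Then (2–1) gives $\mathrm{vol}\,W_i<\mathrm{vol}\,B(y_j,R+1)$. This ball is connected and misses $\partial W_i$, so it lies outside $W_i$. Thus $\partial W_j\cap W_i=\emptyset$, and likewise $\partial W_i\cap W_j=\emptyset$. Since both domains are connected, the claim follows.

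Consequently $\nu_k(\bar X_k)\ge l/2\ge pV_k/2C(R)$, contrary to (1–5). ∎

## §3. Estimation of the number of real components

### 3.1. Notation

Let $m\in(0,1]$ be a Margulis constant for $\mathbf H$, and let $M=\Gamma\backslash\mathbf H$. For $x\in M$ with lift $\tilde x$, put
$$ n(x)=\#\{u\in\Gamma:d(\tilde x,u\tilde x)<m\}. $$
The projection of $B(\tilde x,m/2)$ to $M$ is at most $n(x)$-to-one. The ball $B(\tilde x,2m)$ covers $B(x,m)$ at least $n(x)$ times. With the Bishop–Gromov inequality, this gives
$$ c\le n(x)v(x)\le C. \tag{3–1–1}$$

Each component $T$ of the thin part $\{n\ge2\}$ has the form $\Gamma_0\backslash\tilde T$, where $\Gamma_0$ contains every element that moves a point of $\tilde T$ by less than $m$. The group $\Gamma_0$ is either cyclic loxodromic or parabolic; in the second case it fixes one point at infinity and preserves the horospheres about it [BGS].

Define the *inward flow* $\Phi_t$, $t\ge0$, as motion at unit speed towards the parabolic fixed point, or towards the loxodromic axis, where it stops. It is the downward gradient flow of a convex $\Gamma_0$-invariant function on $\mathbf H$. So it is 1-Lipschitz, does not increase displacements, and descends to $T$.

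Every point of $T$ lies on a trajectory which, followed backwards, leaves $T$. Indeed, the backward ray ends at a point at infinity fixed by no nontrivial element of $\Gamma_0$. Along this ray each displacement increases to infinity, and only finitely many are initially less than $m$.

### 3.2. The thin part of the limit

**Lemma 3.2.1.** *If $x\in T$, then, until the trajectory reaches an axis,*
$$ v(\Phi_tx)\le Ce^{-t/2}v(x). $$

*Proof.* For bounded $t$ this follows from (1–3), so assume that $t$ is large. Let $S=\{u:d(\tilde x,u\tilde x)<m\}$.

The point $\Phi_t\tilde x$ is the projection of $\tilde x$ to a convex $\Gamma_0$-invariant horoball or tube at distance $t$. For $u\in S$, the segment $[\tilde x,u\tilde x]$ stays at distance at least $t-1$ from that set. As the curvature is at most $-\frac14$, projection divides its length by at least $\lambda=\cosh\frac{t-1}2$. Thus $u$ moves $\Phi_t\tilde x$ by less than $m/\lambda$.

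The finite symmetric set $S$ generates an infinite group. Put $j=\lfloor\lambda/3\rfloor$, and choose elements $u_i$ of word length $3i$ for $0\le i<j$. The sets $u_iS$ are disjoint, and all their elements move $\Phi_t\tilde x$ by less than $m$. Hence $n(\Phi_tx)\ge j\,n(x)$. Now apply (3–1–1). ∎

Put $Z_r=\{r\le v\le Ar\}$. We regard this both as a subset of each manifold and as a closed subset of $\mathcal M$. A cusp of full rank would contribute a volume of order $r$ to $Z_r$. The next statement says that everything else contributes less.

**Proposition 3.2.2.** *As $r\to0$, we have $\mu(Z_r)=o(r)$.*

*Proof.* By (3–1–1), there is $t_1>0$ such that $\{v\le At_1\}$ lies in the thin part. Let $r<t_1/A$. Put $Y=\{t_1/A\le v\le At_1\}$. For $x\in Z_r$ and $i=1,2$, define the *shadows*
$$ S_i(x)=\{y\in Y:\Phi_ty\in B(x,i)\text{ for some }t\ge0\}. $$
By Lemma 3.2.1 they are bounded sets. We establish three properties.

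**(i)** *We have $\mathrm{vol}\,S_1(x)\ge t_1$.*

Following a trajectory backwards from $x$, we reach a point $y_0$ with $v(y_0)=t_1$. The ball $B(y_0,1)$ lies in $Y$ by (1–3). It lies in $S_1(x)$ because the flow is 1-Lipschitz.

**(ii)** *For each $y$, we have $\mathrm{vol}\{x\in Z_r:y\in S_2(x)\}\le Cr$.*

Such a point $x$ is within distance 2 of a point of the trajectory of $y$ at which $r/A\le v\le A^2r$. By Lemma 3.2.1, all these points of the trajectory lie on an arc of length at most $C$. So the points $x$ lie in a ball of bounded radius whose centre has $v\le A^2r$. Apply the Bishop–Gromov inequality.

**(iii)** *Suppose that $M$ has no cusp of full rank, and fix $y\in Y$ and $\ell>0$. If $r$ is small enough, every $x\in Z_r$ with $y\in S_1(x)$ satisfies $\mathrm{vol}\,S_2(x)\ge\ell$.*

If the component $T$ containing $y$ is loxodromic, the trajectory of $y$ is compact. Then there are no such $x$ for small $r$.

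Let $T$ be parabolic. Every geodesic issuing from the fixed point meets $\{v=t_1\}\cap T$. So this closed set projects onto the quotient of a horosphere, which is not compact. It is therefore unbounded, and $Y\cap T$ contains infinitely many disjoint unit balls of volume $t_1$. Choose a compact set $Y'\subset Y\cap T$ of volume at least $\ell$.

Lifts of the trajectories to $\tilde T$ are asymptotic to one another. Hence, for all large $t$, every trajectory from $Y'$ passes within distance 1 of $\Phi_ty$. If $x\in Z_r$ and $d(x,\Phi_ty)<1$, then $v(\Phi_ty)\le A^2r$, which forces $t$ to be large when $r$ is small. Then $Y'\subset S_2(x)$, proving (iii).

Now divide $Z_r$ into the part $Z'$ where $\mathrm{vol}\,S_2(x)\ge\ell$ and its complement $Z''$. Let each $x\in Z'$ spread a unit mass uniformly over $S_2(x)$. By (1–6) and (ii),
$$ \mu(Z')\le Cr/\ell. $$
Let each $x\in Z''$ spread a unit mass uniformly over $S_1(x)$. By (1–6), (i) and (ii),
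$$ \mu(Z'')\le\frac{Cr}{t_1}\,\mu\{(M,y):y\text{ receives positive mass}\}. $$
By (iii), Theorem 2.3 and dominated convergence, the last measure tends to zero with $r$. Thus $\limsup_{r\to0}\mu(Z_r)/r\le C/\ell$, and $\ell$ is arbitrary. ∎

Since $Z_r$ is closed in $\mathcal M$, weak convergence gives
$$ \lim_{r\to0}\ \limsup_k\ \frac{\mathrm{vol}(Z_r\subset\bar X_k)}{r\,V_k}=0. \tag{3–2–1}$$
The difference between $g_k$ and $\hat g_k$ does not matter here, by (1–4).

### 3.3. Proof of Theorem 0.4

We use the chopping theorem of Cheeger and Gromov [CG, Theorem 0.1]. Let $F$ be a subset of a complete manifold with $|Rm|\le C$. Then there is a domain $U$ with smooth boundary such that
$$ F\subset U\subset T_1(F),\qquad \mathrm{area}\,\partial U\le C\,\mathrm{vol}(T_1(F)\setminus F),\qquad |II_{\partial U}|\le C. \tag{3–3–1}$$
It can be chosen invariant under the isometries that preserve $F$.

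**Lemma 3.3.1.** *Let $P$ be a closed 3-manifold with sectional curvature at least $-C$. Suppose that a maximal 1-separated subset of $P$ has $N$ points. Then the fundamental groups of the components of $P$ can be generated by $CN$ elements in total.*

*Proof.* Join two of these points by a minimal geodesic whenever their distance is at most 3. By volume comparison, the resulting graph has at most $CN$ edges.

Every loop is homotopic to a product of paths of length at most 3 between vertices. Each such path differs from an edge, or from a constant path, by a loop of length at most 6. The loops of length at most 6 at a given point generate a group with at most $C$ generators, by Gromov's short basis argument [Gro]. These generators and the loops of the graph suffice. ∎

Suppose that Theorem 0.4 fails for some $\varepsilon$. Take a sequence of counterexamples $X_k$ with slopes tending to 3, and pass to the subsequence of Proposition 1.3. Let $\theta>0$. By Lemma 1.2 and (3–2–1), we can fix $r\in(0,1)$ such that, for all large $k$,
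$$ \mathrm{vol}\{v\le Ar\}\le\theta V_k,\qquad \mathrm{vol}\,Z_r\le\theta rV_k. \tag{3–3–2}$$

Let $F'$ be the set of points $x$ with $v(x)\ge r$ for which $\bar B(x,5)$ meets $\Sigma\cup\{|W^-|\ge\eta\}$. By Lemma 1.1, there are $R$ and $a>0$, independent of large $k$, such that $\nu(B(x,R))\ge a$ for all $x\in F'$. So (1–4) gives
$$ \mathrm{vol}\,T_1(F')=o(V_k). \tag{3–3–3}$$

Put $F=\{v\le r\}\cup F'$. This set is closed, contains $T_5(\Sigma)$, and is invariant under any real structure. By (1–3),
$$ T_1(F)\setminus F\subset Z_r\cup T_1(F'). \tag{3–3–4}$$

The curvature is bounded on $T_5(X_k\setminus F)$, but possibly not deep inside $F$. We remove this obstacle by a conformal change. Smoothing a function of the distance to $X_k\setminus F$ gives an invariant function $0\le\psi\le1$, equal to 1 on $T_1(X_k\setminus F)$, supported in $T_4(X_k\setminus F)$, and with $|\nabla\psi|,|\nabla^2\psi|\le C$. For sufficiently small $\xi>0$, the metric
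$$\big(\xi+(1-\xi)\psi\big)^{-2}\hat g_k$$
has $|Rm|\le C$ everywhere, and it equals $g_k$ on $T_1(X_k\setminus F)$.

Apply (3–3–1) in this metric. We obtain an invariant domain $U\supset F$, with boundary $P$. By (3–3–2)–(3–3–4), for large $k$ and in the metric $g_k$,
$$ \mathrm{vol}\,U\le2\theta V_k,\qquad\mathrm{area}\,P\le C\theta rV_k,\qquad|II_P|\le C. $$
Property (a) holds because $|W^-|<\eta$ outside $F$. By (1–1) and (1–5), $|\chi(U)|\le C\theta V_k$.

By the Gauss equation, $P$ has bounded intrinsic curvature. Let $B$ be an intrinsic ball of radius $\frac12$ about $x\in P$. The normal exponential map on $B\times[-c,c]$ has bounded Jacobian, and its image contains an ambient ball of definite radius about $x$. To see the latter, lift to a ball in $T_xX_k$, where the sheet of $P$ through the origin is a graph over a disc of definite radius. Hence
$$\mathrm{area}\,B\ge c\,v(x)\ge cr.$$

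A 1-separated subset of $P$ therefore has at most $C\theta V_k$ points. This bounds the number of components of $P$ and, by Lemma 3.3.1, the number of generators. Since $V_k\le Cc_2(X_k)$, a small enough $\theta$ gives (b) and (c). This contradicts the choice of the $X_k$. ∎

### 3.4. Proof of Theorem 0.1

The minimal model of a surface of general type is unique, so it inherits the real structure. Passing to it preserves $s$, $\beta$ and $\gamma$. It does not increase $c_2$, and it does not decrease the slope, $s_{sph}$ or $s_+$. We may therefore assume that $X$ is minimal.

Apply Theorem 0.4 with $\varepsilon/8$. Put $N=\varepsilon c_2/8$ and $P=\partial U$.

**Lemma 3.4.1.** *Let $L$ be the constant system $\mathbf Z/2$, or a unitary local system of rank one on $X(\mathbf C)$. Then*
$$ b_2(U;L)\le4N+2b_1(X;L),\qquad\sum_ib_i(U;L)\le7N+4b_1(X;L). $$

*Proof.* By (c), both $b_0(P;L)$ and $b_1(P;L)$ are at most $N$. The Mayer–Vietoris sequence gives $b_1(U;L)\le b_1(X;L)+N$. By duality and the exact sequence of the pair,
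$$ b_3(U;L)=b_1(U,P;L)\le b_0(P;L)+b_1(U;L). $$
So $b_1(U;L)+b_3(U;L)\le2b_1(X;L)+3N$. Both inequalities now follow from $\chi(U)\le N$. ∎

Outside $U$, the set $X(\mathbf R)$ is the fixed locus of an isometry, so it is totally geodesic. By (a), a component disjoint from $U$ is negatively curved and has $\chi<0$. Thus every component with $\chi\ge0$ meets $U$. Smith's inequality for the involution of $U$ gives
$$ s_+\le b_0(U^\sigma)\le b_*(U)\le7N+4\beta\le\varepsilon c_2+4\beta. $$

A spherical component either meets $P$ or lies in the interior of $U$. By Smith's inequality for $P$, the number of the first kind is at most
$$b_0(P^\sigma)\le b_*(P)\le4N.$$

Spheres of the second kind are disjoint and have self-intersection $-2$. Any unitary local system $L$ of rank one is trivial on each of them. So they define classes in $H_2(U;L)$ with a nondegenerate diagonal intersection matrix, and their number is at most $b_2(U;L)$. By Lemma 3.4.1,
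$$ s_{sph}\le8N+2b_1(X;L). $$

If the Albanese image has dimension at most 1, take $L$ trivial; then $b_1(X;L)=2\gamma$. If it has dimension 2, the generic vanishing theorem [GL] gives $H^1(X,\mathcal L^{\pm1})=0$ for general $\mathcal L\in\operatorname{Pic}^0X_{\mathbf C}$. By the Hodge decomposition, the corresponding unitary system has $b_1(X;L)=0$. In both cases $s_{sph}\le\varepsilon c_2+4\gamma$. ∎

### 3.5. Geometric applications

*Proof of Theorem 0.2.* A closed connected surface has $b_*=4-\chi$. This is always at least 2, and it is at least 5 if $\chi<0$. By Smith's inequality,
$$ 5s-3s_+\le b_*(X(\mathbf R))\le b_*(X(\mathbf C))=c_2+4\beta. $$
If $X(\mathbf R)$ is orientable, the left side can be replaced by $6s-4s_+$. Also $\chi(X(\mathbf R))\le2s_+$. Now apply Theorem 0.1 with $\varepsilon/2$. ∎

*Proof of Corollary 0.3.* Since $\sigma$ has a fixed point, $\pi_1(X(\mathbf C))$ surjects onto the fundamental group of the closed manifold $X(\mathbf C)/\sigma$. By duality, $H^3(X(\mathbf C)/\sigma;\mathbf Z/2)=0$. Under this condition, Nikulin's formula ([N]; see [NS, Theorem 3.8.2]) states that
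$$ \dim{}_2Br(X)=2s-1+h^{2,0}+h^{1,1}_--\rho_+, $$
where $h^{1,1}_-$ is the dimension of the $(-1)$-eigenspace of $\sigma$ on $H^{1,1}$.

The Lefschetz fixed point formula gives $h^{2,0}+h^{1,1}_-=(c_2-\chi(X(\mathbf R)))/2$. Apply Theorem 0.2, and note that the target of (0–1) has dimension $s$. ∎

### 3.6. A remark about what remains open

The proof uses compactness and gives no explicit value of $\delta$. In particular, it says nothing about surfaces of degree $d$ in $\mathbf P^3$, whose slope tends to 1. For these, (0–2) allows about $\frac5{12}d^3$ components, while the constructions of [Bi] and [Br] give about $\frac38d^3$.

It is natural to ask whether Miyaoka's inequality
$$s_{sph}\le\tfrac29(3c_2-c_1^2)$$
holds for every real surface of general type. We have not proved this. For $\gamma=0$, Theorem 0.1 is its qualitative form.
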